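\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\w}{\omega}
\newcommand{\s}{\sigma}
\newcommand{\bS}{\boldsymbol{\Sigma}}
\newcommand{\bP}{\boldsymbol{\Pi}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\tle}{\trianglelefteq}
\newcommand{\tl}{\vartriangleleft}
\newcommand{\conc}{{}^\frown}
\newcommand{\rest}{{\upharpoonright}}
\newcommand{\rt}{\langle\rangle}
\DeclareMathOperator{\cl}{cl}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

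\title{Injectivity, determinacy, and graph colourings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every countable $\alpha\ge3$ we construct a Borel matching that has no countable $\bS^0_\alpha$ colouring and maps continuously and \emph{injectively} into every analytic graph with no such colouring. Under determinacy it does so for \emph{all} graphs on separable metrisable spaces. For coanalytic graphs, the dichotomy holds if and only if $\w_1$ is inaccessible to reals. Without injectivity, we obtain the dichotomy at every level and in every dimension $d\le\w$.
\end{abstract}

\maketitle

\section{Introduction}

The theory of definable colourings is built around the $\mathbb G_0$ dichotomy.

\begin{theorem}[Kechris, Solecki, Todor\v{c}evi\'c \cite{KST}]\label{thm:G0}
A single Borel directed graph $\mathbb G_0$ on $2^\w$ has the following property: an analytic directed graph on a Polish space receives a continuous homomorphism from $\mathbb G_0$ if and only if it has no countable Borel colouring.
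\end{theorem}

Lecomte and Zelen\'y conjectured an analogue for each level of the Borel hierarchy, and established the first three cases.

\begin{theorem}[Lecomte, Zelen\'y \cite{LZ}]\label{thm:LZ}
Let $1\le\alpha\le3$. Among the analytic directed graphs on Polish spaces (zero-dimensional if $\alpha=1$) that have no countable $\bS^0_\alpha$ colouring, there is a least one with respect to continuous homomorphisms.
\end{theorem}

Greenberg, Lecomte, Turetsky and Zelen\'y \cite{GLTZ} proved a weak version at all levels, in which the homomorphisms are continuous only for finer topologies. They also defined candidates $H_\alpha$ for least graphs when $\alpha$ is a double successor, and showed that $H_3$ is least.

Theorem~\ref{thm:G0} has two limitations. First, the homomorphism cannot be required to be injective, whichever graph is put in place of $\mathbb G_0$ \cite{Lec07}; see also \cite{LZinj}. Second, it fails for coanalytic graphs. Indeed, join two codes of well-orderings when their order types differ. This graph has no countable colouring, while by boundedness all of its analytic subgraphs have countable Borel colourings. For graphs that are not analytic one therefore turns to colourings by ordinals \cite{Kanovei}.

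We show that the level-by-level dichotomy has neither limitation. For $2\le d\le\w$, a \emph{$d$-dimensional hypergraph} on $X$ is a set $G\subseteq X^d$ of non-constant tuples, its \emph{edges}. It is \emph{uniform} if its edges are injective. A directed graph is thus a uniform hypergraph of dimension~$2$. A set $C$ is \emph{independent} if $G\cap C^d=\emptyset$. A \emph{countable $\bS^0_\alpha$ colouring} is a cover of $X$ by countably many independent $\bS^0_\alpha$ sets. If $\alpha\ge2$ or $X$ is zero-dimensional, the reduction property turns such a cover into a partition.

\begin{theorem}[$\mathsf{ZF+DC}$]\label{thm:main}
Let $1\le\alpha<\w_1$ and $2\le d\le\w$. There is a uniform Borel $d$-dimensional hypergraph $\MM^d_\alpha$, with pairwise disjoint edges, on a zero-dimensional Polish space, with the following property. Let $G$ be a $d$-dimensional hypergraph on a separable metrisable space $X$. Suppose that $X$ and $G$ are analytic, or that the axiom of determinacy holds. Then exactly one of the following holds:
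\begin{enumerate}[label=\textup{(\arabic*)}]
\item $G$ has a countable $\bS^0_\alpha$ colouring;
\item there is a continuous homomorphism from $\MM^d_\alpha$ to $G$.
\end{enumerate}
If $\alpha\ge3$, $d<\w$ and $G$ is uniform, then the homomorphism in \textup{(2)} can be taken to be injective.
\end{theorem}

The case of analytic directed graphs, without injectivity, is the statement conjectured in \cite{LZ}. We prove it along the way, but our main concern is with injectivity and with arbitrary graphs. For the latter we can identify the set theory that is needed.

\begin{theorem}[$\mathsf{ZFC}$]\label{thm:strength}
Let $3\le\alpha<\w_1$ and $2\le d\le\w$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The following are equivalent:
\begin{enumerate}[label=\textup{(\roman*)}]
\item the conclusion of Theorem~\ref{thm:main} holds for all $\bP^1_1$ hypergraphs on Polish spaces;
\item it holds for all $\bS^1_2$ hypergraphs on Polish spaces;
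\item $\w_1^{L[r]}<\w_1$ for every real $r$.
\end{enumerate}
\item After the L\'evy collapse of an inaccessible cardinal to $\w_1$, the conclusion holds whenever $X$ is a subspace of a Polish space and $X$, $G$ are definable from a countable sequence of ordinals.
\end{enumerate}
Hence $\mathsf{ZF+DC}$ together with the conclusion for all $X$ and $G$ is equiconsistent with the existence of an inaccessible cardinal.
\end{theorem}

In $\mathsf{ZFC}$, the dichotomy for arbitrary hypergraphs on Polish spaces holds exactly when $\alpha\le2$ (Propositions \ref{prop:low} and~\ref{prop:thin}). Injectivity is impossible in dimension $\w$ (Proposition~\ref{prop:omega}) and at level~$1$ \cite[\S3]{LZ}. At level $2$ it can be obtained for Polish spaces from a different hypergraph (Remark~\ref{rmk:two}).

Our main tool is the method of \emph{true stages} of Montalb\'an \cite{Montalban}, or equivalently the representation theorem of Debs and Saint Raymond \cite{DSR}. We use a game that descends from that of Louveau and Saint Raymond \cite{LSR}, in the form given by Day, Greenberg, Harrison-Trainor and Turetsky \cite{DGHT}. The new ingredient is a way of running two true stage systems together, one ordering time and the other ordering the approximations to vertices. It lets us build the vertices of an edge one at a time, so that each is controlled by a condition that does not mention the others. For earlier work in infinite dimension see \cite{Lec09}, and see \cite{CMS} for the second level, including results under determinacy.

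In Section~\ref{sec:true} we develop the true stage machinery. In Section~\ref{sec:graphs} we define $\MM^d_\alpha$ and show that it is not colourable. Section~\ref{sec:game} introduces the game and proves the dichotomy, and Section~\ref{sec:inj} proves injectivity. In Section~\ref{sec:beyond} we prove Theorem~\ref{thm:strength}. We end with some questions in Section~\ref{sec:questions}. Until Section~\ref{sec:beyond} we work in $\mathsf{ZF+DC}$.

\section{True stages}\label{sec:true}

The ideas of this section come from \cite{DSR,Montalban,DGHT,GLTZ}. We give proofs because we need the results for abstract trees.

Write $\alpha=1+\eta$. Fix an injection $\beta\mapsto a_\beta$ from $\eta$ to $\w$, with $a_0=0$ if $\eta>0$. A \emph{tree} is a countable partial order with a least element, the root, in which the predecessors of each node form a finite chain. A \emph{branch} is an infinite chain that is closed under predecessors.

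\subsection{Systems}

\begin{definition}
Let $(\le_\beta)_{\beta\le\eta}$ be tree orders on a set $T$, with a common root. Write $\pi_\beta(t)$ for the immediate $\le_\beta$-predecessor of $t$, and $|t|_\beta$ for the number of its strict $\le_\beta$-predecessors. The sequence is a \emph{system} if:
\begin{enumerate}[label=(S\arabic*)]
\item the orders decrease with $\beta$, and ${\le_\lambda}=\bigcap_{\beta<\lambda}{\le_\beta}$ for limit $\lambda$;
\item if $r\le_\beta s\le_\beta t$ and $r\le_{\beta+1}t$, then $r\le_{\beta+1}s$;
\item $\pi_{\beta+1}$ is not constant on any infinite $\le_\beta$-chain;
\item if $s\le_\beta t$ and $|s|_\beta\le a_\beta$, then $s\le_{\beta+1}t$.
\end{enumerate}
\end{definition}

Suppose that $\phi$ maps a tree $(T',\le)$ to $(T,\le_0)$, preserving the root and immediate predecessors. The \emph{pullback} of the system is defined by letting $s\le_\beta t$ if $s\le t$ and $\phi(s)\le_\beta\phi(t)$. It is again a system, since $\phi$ is an isomorphism on the predecessors of each node.

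A \emph{subtree} of $T$ is a subset, possibly empty, closed under $\le_0$-predecessors.

\begin{definition}
For a subtree $S$, let $S_0=S$, let $S_\lambda=\bigcap_{\beta<\lambda}S_\beta$ for limit $\lambda$, and let
\[
S_{\beta+1}=\{s\in S_\beta:(\forall r\le_{\beta+1}s)(\forall t\in S_\beta)\ (r\le_\beta t\rightarrow r\le_{\beta+1}t)\}.
\]
\end{definition}

These are the analogues of the strongly correct strings of \cite{DGHT}. By induction, $S_\beta$ is closed under $\le_\beta$-predecessors, and contains the root if $S$ does.

\begin{lemma}\label{lem:limit}
Let $\lambda\le\eta$ be a limit and let $k<\w$. There is $\gamma<\lambda$ such that whenever $|s|_\gamma\le k$, we have $s\le_\gamma t\Leftrightarrow s\le_\lambda t$ for all $t$, and $s\in S_\gamma\Leftrightarrow s\in S_\lambda$ for all subtrees $S$.
\end{lemma}

\begin{proof}
Choose $\gamma$ such that $a_\beta\ge k$ for all $\beta\in[\gamma,\lambda)$. For such $\beta$, if $r\le_\beta s$ then $|r|_\beta\le a_\beta$, so by (S4), $r\le_\beta t$ implies $r\le_{\beta+1}t$. Both statements follow by induction on $\beta\in[\gamma,\lambda]$.
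\end{proof}

\begin{lemma}\label{lem:extension}
Let $s\in S_\beta$, and let $c\in S$ satisfy $\pi_0(c)=s$. There is $t\in S_\beta$ such that $c\le_0t$ and $\pi_\beta(t)=s$.
\end{lemma}

\begin{proof}
We use induction on $\beta$. For $\beta=0$ take $t=c$. At a limit $\lambda$, apply Lemma~\ref{lem:limit} with $k=|s|_0+1$. The node $t$ obtained at level $\gamma$ has $|t|_\gamma\le k$, so it works at level $\lambda$.

Suppose that $s\in S_{\beta+1}$, and let
\[
E=\{t\in S_\beta: c\le_0t\text{ and }\pi_{\beta+1}(t)=s\}.
\]
Since $s\in S_{\beta+1}$, the node obtained at level $\beta$ belongs to $E$. By (S3), $E$ has a $\le_\beta$-maximal element $t$. We claim that $t\in S_{\beta+1}$.

If not, then as $s\in S_{\beta+1}$, there is $u\in S_\beta$ with $t<_\beta u$ and $t\not\le_{\beta+1}u$. Choose $|u|_\beta$ minimal, so that $t\le_{\beta+1}\pi_\beta(u)$. Let $r=\pi_{\beta+1}(u)$. Since $s\in S_{\beta+1}$ we have $s<_{\beta+1}u$, so $s\le_{\beta+1}r$. By (S2), $r\le_{\beta+1}\pi_\beta(u)$, so $r$ and $t$ are $\le_{\beta+1}$-comparable. As $t\not\le_{\beta+1}u$, we get $r<_{\beta+1}t$, and so $r=s$. Thus $u\in E$, contradicting the maximality of $t$.
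\end{proof}

\begin{lemma}\label{lem:branch}
If $b$ is a $\le_0$-branch, then $b_\beta$ is a $\le_\beta$-branch that includes every infinite $\le_\beta$-chain contained in $b$. In particular it is the only $\le_\beta$-branch contained in $b$.
\end{lemma}

\begin{proof}
By induction $b_\beta$ is a $\le_\beta$-chain, and it is infinite by Lemma~\ref{lem:extension}. The inclusion is also proved by induction, and only the successor step needs comment. Let $C\subseteq b$ be an infinite $\le_{\beta+1}$-chain, so $C\subseteq b_\beta$. Suppose that $r\le_{\beta+1}s\in C$ and $r\le_\beta t\in b_\beta$. Take $u\in C$ above both $s$ and $t$. Then $r\le_\beta t\le_\beta u$ and $r\le_{\beta+1}u$, so $r\le_{\beta+1}t$ by (S2). Hence $s\in b_{\beta+1}$.
\end{proof}

\begin{lemma}\label{lem:complexity}
Let $X$ be metrisable and let $(S^x)_{x\in X}$ be subtrees such that each set $\{x:s\in S^x\}$ is open. Then each set $\{x:s\in S^x_\beta\}$ is $\bS^0_{1+\beta}$.
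\end{lemma}

\begin{proof}
We have $s\in S^x_{\beta+1}$ if and only if $s\in S^x_\beta$ and $t\notin S^x_\beta$ for all $t$ in a countable set that does not depend on $x$. At limit levels use Lemma~\ref{lem:limit} with $k=|s|_0$.
\end{proof}

\subsection{Representing Borel sets}

Consider a system on $\w^{<\w}$ in which $\le_0$ is the extension order $\preceq$. Identify $x\in\w^\w$ with the branch of its initial segments, and let $[s]_\beta=\{x:s\in x_\beta\}$. A union of sets of this form is called \emph{$\beta$-open}. If $O$ is $\beta$-open and $x\in O$, then $[t]_\beta\subseteq O$ for all but finitely many $t\in x_\beta$. It follows that $O$ is $\gamma$-open for all $\gamma\ge\beta$.

\begin{proposition}\label{prop:rep}
For any countable family of $\bS^0_\alpha$ subsets of $\w^\w$, there is a system on $\w^{<\w}$, starting with $\preceq$, for which all of them are $\eta$-open.
\end{proposition}

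\begin{proof}
Choose countable families $\mathcal F_\beta\subseteq\bS^0_{1+\beta}$ for $\beta\le\eta$, with $\mathcal F_\eta$ the given one, such that for $\beta>0$ each member of $\mathcal F_\beta$ is a union of complements of members of $\bigcup_{\gamma<\beta}\mathcal F_\gamma$. We define the orders by recursion, taking intersections at limits. We ensure that complements of members of $\mathcal F_\beta$ are $(\beta+1)$-open. By induction, the members of $\mathcal F_\beta$ are then $\beta$-open. The lemmas above apply to the part of the system that has already been defined.

Given $\le_\beta$, list $\mathcal F_\beta\cup\{\w^\w\}$ as $(O_n)$, with $O_n=\w^\w$ for all $n\le a_\beta$ and for infinitely many $n$. Let $p(t)$ be the least $n\notin\{p(s):s<_\beta t\}$ such that $[t]_\beta\subseteq O_n$. Define
\[
s\le_{\beta+1}t\iff s\le_\beta t\text{, and }p(s)\le p(u)\text{ whenever }s\le_\beta u\le_\beta t.
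\]
This relation is transitive and satisfies (S2). If $|s|_\beta\le a_\beta$ then $p(s)=|s|_\beta$, which gives (S4) and shows that $\le_{\beta+1}$ is a tree order with the same root. For (S3), suppose that $t<_\beta t'$ and $\pi_{\beta+1}(t)=\pi_{\beta+1}(t')$. The node $u$ that minimises $p$ on the $\le_\beta$-interval from $t$ to $t'$ satisfies $u\le_{\beta+1}t'$, so $u=t'$. Hence $p(t')<p(t)$, and there is no infinite chain of such nodes.

Since $p$ is injective on $x_\beta$ and $O_n$ is $\beta$-open, we have $x\in O_n$ if and only if $n\in p[x_\beta]$. Let $x\notin O_n$, and choose $s\in x_{\beta+1}$ with $p(s)>n$. If $y\in[s]_{\beta+1}$, then $p$ does not take the value $n$ on $y_\beta$ up to $s$, since $x\notin O_n$. After $s$ its values exceed $p(s)$. So $[s]_{\beta+1}$ is disjoint from $O_n$.
\end{proof}

\section{The hypergraphs $\MM^d_\alpha$}\label{sec:graphs}

For $e,y\in\w^\w$ let $(e\oplus y)(k)=\langle e(k),y(k)\rangle$, using a bijective pairing function. From a universal set we obtain $\bS^0_\alpha$ sets $\mathcal U_j\subseteq\w^\w$ with this property: for every sequence $(D_j)$ of $\bS^0_\alpha$ subsets of $\w^\w$ there is $e$ such that for all $j$ and $y$,
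\begin{equation}\label{eq:univ}
y\in D_j\iff e\oplus y\in\mathcal U_j.
\end{equation}
Fix a system $(\le_\beta)$ on $\w^{<\w}$ for which all the sets $\mathcal U_j$ are $\eta$-open. Fix also $\iota\colon\w\to d$ that takes each value infinitely often.

\subsection{Stages and requests}

A \emph{stage} is an element of $\w^{<\w}$. For a nonempty stage $t$, let $t^-$ be $t$ without its last entry. A stage serves both as a moment of time and as a node of a second tree, whose branches will be our vertices. At time $t$ we issue a \emph{request} $\rho(t)$, naming the node to which the next stage is attached. The plan is to grow one branch until it appears to have a colour, and then to split it into $d$ branches and grow these in turn.

\begin{definition}\label{def:stages}
By recursion on $|t|$ we define a string $\s(t)$, a stage $\rho(t)\preceq t$, and, for $t\ne\rt$ and $\beta\le\eta$, stages $\pi_\beta(t),h_\beta(t)\prec t$. Let $\s(\rt)=\rho(\rt)=\rt$. Suppose that $t=t^-\conc k$.
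\begin{enumerate}[label=(\roman*)]
\item Let $\pi_0(t)=\rho(t^-)$ and $\s(t)=\s(\pi_0(t))\conc k$. Let $\tle_0$ be the tree order with predecessor function $\pi_0$. Let $(\tle_\beta)$ be the pullback of $(\le_\beta)$ by $\s$. From now on, $\pi_\beta$ denotes the predecessor function of $\tle_\beta$.
\item Let $c\tle_0t$ be the stage with $\pi_0(c)=\pi_\beta(t)$, and let $h_\beta(t)=c^-$. Let $\preceq_\beta$ be the tree order with predecessor function $h_\beta$.
\item Call a nonempty stage $s$ \emph{marked} if $[\s(s)]_\eta\subseteq\mathcal U_j$ for some $j$. List the $\preceq_\eta$-predecessors of $t$ as $\rt=t_0\prec\dots\prec t_n=t$, and write $n(t)=n$. Let $m$ be least such that $t_m$ is marked, with $m=\w$ if there is none. Let $\rho(t)=t_j$, where $j\le n$ is greatest such that $j\le m$ or $\iota(j)=\iota(n+1)$.
\end{enumerate}
We call $t$ \emph{early} if $m=\w$, \emph{splitting} if $m=n$, and \emph{late} if $m<n$. The empty stage is early, and $n(\rt)=0$.
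\end{definition}

So $h_\beta(t)$ is the time at which the request that led from $\pi_\beta(t)$ to $t$ was issued. Note that $h_0(t)=t^-$, so $\preceq_0$ is $\preceq$, and that $\rho(t)\preceq_\eta t$.

\begin{lemma}\label{lem:two}
Let $t\ne\rt$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\rho(h_\beta(t))=\pi_\beta(t)$. If $\rt\ne u\tle_0t$ and $\pi_\gamma(u)=\pi_\beta(t)$, then $h_\gamma(u)=h_\beta(t)$.
\item If $s\tle_\beta t$, or if $s\preceq_\gamma t$ for some $\gamma\ge\beta$, then $s\preceq_\beta t$.
\item If $h_{\beta+1}(t)\ne h_\beta(t)$, then there is a stage $u$, with more than $a_\beta$ strict $\tle_\beta$-predecessors, such that
\[
h_{\beta+1}(u)=h_{\beta+1}(t),\qquad u\tle_{\beta+1}\pi_\beta(t),\qquad u\preceq_{\beta+1}h_\beta(t).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is immediate from the definition. We prove (b) by induction on $|t|$. We have $\pi_\beta(t)=\rho(h_\beta(t))\preceq_\eta h_\beta(t)$, so by induction $\pi_\beta(t)\preceq_\beta h_\beta(t)\prec_\beta t$. This gives the first implication. For the second, let $u\tle_\beta t$ satisfy $\pi_\beta(u)=\pi_\gamma(t)$. Then $h_\gamma(t)=h_\beta(u)\prec_\beta u\preceq_\beta t$, and we apply the induction hypothesis to $h_\gamma(t)$.

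In (c) we have $\pi_{\beta+1}(t)\ne\pi_\beta(t)$, so $\pi_{\beta+1}(t)\tl_{\beta+1}\pi_\beta(t)$ by (S2). Let $u\tle_{\beta+1}\pi_\beta(t)$ satisfy $\pi_{\beta+1}(u)=\pi_{\beta+1}(t)$. Then $h_{\beta+1}(u)=h_{\beta+1}(t)$ by (a), and $u\preceq_{\beta+1}\pi_\beta(t)\preceq_{\beta+1}h_\beta(t)$ by (a) and (b). Finally, $u\tl_\beta t$ holds and $u\tl_{\beta+1}t$ does not, so (S4) gives the bound.
\end{proof}

\begin{proposition}\label{prop:time}
$(\preceq_\beta)_{\beta\le\eta}$ is a system.
\end{proposition}

\begin{proof}
(S1) The orders decrease by Lemma~\ref{lem:two}(b). For limit $\lambda$ and any $u\ne\rt$, we have $\pi_\beta(u)=\pi_\lambda(u)$, and hence $h_\beta(u)=h_\lambda(u)$, for all large $\beta<\lambda$. This gives continuity.

(S2) By Lemma~\ref{lem:two}(c), we always have $h_{\beta+1}(t)\preceq_{\beta+1}h_\beta(t)$. So $r\prec_{\beta+1}t$ implies $r\preceq_{\beta+1}h_\beta(t)$, and we iterate this.

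(S3) Suppose that $s\prec_\beta t$ and $h_{\beta+1}(s)=h_{\beta+1}(t)=r$. We show, by induction on $|t|$, that $s\tl_\beta t$. Since $r\prec s\preceq h_\beta(t)$, Lemma~\ref{lem:two}(c) applies and gives a stage $u\tl_\beta t$ with $h_{\beta+1}(u)=r$. The stages $u$ and $s$ are $\preceq_\beta$-comparable. If $u\prec_\beta s$, then $u\preceq_{\beta+1}h_\beta(t)$ and (S2) give $u\prec_{\beta+1}s$, which is impossible as $h_{\beta+1}(u)=h_{\beta+1}(s)$. So $s\preceq_\beta u$, and by induction $s\tle_\beta u\tl_\beta t$. Thus an infinite $\preceq_\beta$-chain on which $h_{\beta+1}$ has constant value $r$ would be a $\tle_\beta$-chain on which $\pi_{\beta+1}$ has constant value $\rho(r)$. There is no such chain.

(S4) Suppose that $s\prec_\beta t$ and that $s$ has at most $a_\beta$ strict $\preceq_\beta$-predecessors. By induction on $|t|$, $s\preceq_{\beta+1}h_\beta(t)$. If $h_{\beta+1}(t)=h_\beta(t)$ we are done. Otherwise take $u$ from Lemma~\ref{lem:two}(c). It is $\preceq_{\beta+1}$-comparable with $s$, and has more $\preceq_\beta$-predecessors than $s$. So $s\prec_{\beta+1}u$, and $s\preceq_{\beta+1}h_{\beta+1}(u)=h_{\beta+1}(t)$.
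\end{proof}

\subsection{Vertices and edges}

Let $\VV$ be the set of $\tle_0$-branches, with the topology generated by the sets $\{v:t\in v\}$. This is a zero-dimensional Polish space. The \emph{run} of $v\in\VV$ is $\bigcup v\in\w^\w$.

Let $z\in\w^\w$. By Proposition~\ref{prop:time} and Lemma~\ref{lem:branch}, there is a unique $\preceq_\eta$-branch $t_0\prec t_1\prec\cdots$ of initial segments of $z$. We call its members the \emph{true stages} of~$z$. Let $m(z)$ be least such that $t_{m(z)}$ is marked, with $m(z)=\w$ if there is none. Since $h_\eta(t_{n+1})=t_n$, we have $\pi_\eta(t_{n+1})=\rho(t_n)$. By the definition of $\rho$, the $\tle_\eta$-branches consisting of true stages of $z$ are therefore exactly the sets
\[
\{t_n:n\le m(z)\text{ or }\iota(n)=i\}\qquad(i<d).
\]
Let $v_i(z)\in\VV$ be the closure of the $i$th set under $\tle_0$-predecessors. If $m(z)=\w$ these vertices coincide. If $m(z)<\w$ they are distinct, by the uniqueness in Lemma~\ref{lem:branch}.

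\begin{definition}
Let
\[
\MM=\MM^d_\alpha=\{(v_i(z))_{i<d}:m(z)<\w\},\qquad\II=\{v_0(z):m(z)=\w\}.
\]
\end{definition}

\begin{lemma}\label{lem:vertices}
The vertices with run $z$ are exactly the $v_i(z)$. Hence the edges of $\MM$ are pairwise disjoint, and $\II$ is the set of vertices that lie on no edge. Both $\MM$ and $\II$ are Borel.
\end{lemma}

\begin{proof}
If $v$ has run $z$, then the $\tle_\eta$-branch contained in $v$ is an infinite $\preceq_\eta$-chain, by Lemma~\ref{lem:two}(b). So it consists of true stages of $z$, and $v=v_i(z)$ for some $i$. The run depends continuously on $v$, and the functions $m$ and $v_i$ are Borel by Lemma~\ref{lem:complexity}.
\end{proof}

\subsection{Non-colourability}

\begin{theorem}\label{thm:noncol}
The set $\II$ is not covered by countably many $\MM$-independent $\bS^0_\alpha$ subsets of $\VV$.
\end{theorem}

\begin{proof}
Fix a bijection $\#\colon\w^{<\w}\to\w$. For a vertex $v=\{v^0\tl_0v^1\tl_0\cdots\}$, let $\s(v)=\bigcup_k\s(v^k)$ and let $y_v(k)=\#((v^{k+1})^-)$. Since $v^k=\rho((v^{k+1})^-)$, the map $v\mapsto y_v$ is a topological embedding of $\VV$ into $\w^\w$.

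Let $C_j\subseteq\VV$ be $\bS^0_\alpha$ sets. Choose $\bS^0_\alpha$ sets $D_j\subseteq\w^\w$ with $v\in C_j\Leftrightarrow y_v\in D_j$, and take $e$ as in \eqref{eq:univ}. Define $z$ recursively by
\[
z(l)=\langle e(k),\#(z\rest l)\rangle,\qquad\text{where }k=|\s(\rho(z\rest l))|.
\]
If $v$ has run $z$ and $v^{k+1}=z\rest(l+1)$, then $\rho(z\rest l)=v^k$, so $\s(v)(k)=z(l)=\langle e(k),y_v(k)\rangle$. Hence $\s(v)=e\oplus y_v$, and $v\in C_j$ if and only if $\s(v)\in\mathcal U_j$. Note also that $\s$ maps the $\tle_\eta$-branch in $v$ onto the $\le_\eta$-branch in $\s(v)$.

Let $(t_n)$ be the true stages of $z$. If $m=m(z)<\w$, choose $j$ with $[\s(t_m)]_\eta\subseteq\mathcal U_j$. Then every $v_i(z)$ lies in $C_j$, so $C_j$ is not independent. If $m(z)=\w$, then no $[\s(t_n)]_\eta$ with $n>0$ is contained in any $\mathcal U_j$. As these sets are $\eta$-open, the vertex $v_0(z)\in\II$ lies in no $C_j$.
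\end{proof}

\section{A game}\label{sec:game}

Let $X$ be a nonempty Polish space with a complete metric. A \emph{pair} $(A,G)$ consists of a set $A\subseteq X$ and a $d$-dimensional hypergraph $G$ on $X$. The pair is \emph{colourable} if $A$ is covered by countably many $G$-independent $\bS^0_\alpha$ subsets of $X$. A \emph{homomorphism into} $(A,G)$ is a continuous map $f\colon\VV\to X$ that sends $\II$ into $A$ and edges of $\MM$ to edges of $G$. By Theorem~\ref{thm:noncol}, there is no homomorphism into a colourable pair. We say that \emph{the dichotomy holds} for a pair if it is colourable or there is a homomorphism into it.

Suppose that $A$ and $G$ are the projections of sets $A^*\subseteq X\times\w^\w$ and $G^*\subseteq X^d\times\w^\w$. Fix a countable base of nonempty open subsets of $X$, and let $U_{\rt}=X$.

\begin{definition}
In round $l$ of the game, player~II has already played a stage $t=z\rest l$. Player~I plays a number $w(l)$ and a basic open set $U$ of diameter at most $2^{-l}$, whose closure is contained in $U_{\rho(t)}$. Player~II then plays a number $z(l)$, and we set $U_{z\rest(l+1)}=U$.

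At the end, let $(t_n)$ be the true stages of $z$, let $m=m(z)$, and let $x_i$ be the unique point of $\bigcap_{t\in v_i(z)}U_t$. Player~I wins if either
\begin{itemize}
\item $m=\w$ and $\big(x_0,(w(|t_k|))_{k<\w}\big)\in A^*$; or
\item $m<\w$ and $\big((x_i)_{i<d},(w(|t_{m+k}|))_{k<\w}\big)\in G^*$.
\end{itemize}
\end{definition}

\begin{theorem}\label{thm:game}
If player~I has a winning strategy, there is a homomorphism into $(A,G)$. If player~II has a winning strategy, then $(A,G)$ is colourable.
\end{theorem}

\begin{proof}
A strategy for player~I assigns a set $U_t$ to every stage $t$. Let $f(v)$ be the unique point of $\bigcap_{t\in v}U_t$. Then $f$ is continuous, and if the strategy is winning then $f$ is a homomorphism into $(A,G)$.

Now fix a winning strategy for player~II. Let $Q$ be the countable set of positions consistent with it in which player~I is to move. For $p\in Q$, let $t(p)$ be the sequence of moves of player~II, and let $U_p$ be the last open set played, or $X$ if $p$ is empty. The initial segments of $p$ in $Q$ correspond to those of $t(p)$. So $\rho$, $\pi_\beta$, $h_\beta$ and the terms early, splitting and late make sense for positions. The functions $\pi_\beta$ are the predecessor functions of a system $(\tle_\beta)$ on $Q$, the pullback by $p\mapsto t(p)$.

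For $x\in X$, the set $S^x=\{p\in Q:x\in U_p\}$ is a subtree for this system, and contains the root. By Lemma~\ref{lem:complexity}, each set
\[
C_p=\{x\in X:p\in S^x_\eta\}
\]
is $\bS^0_\alpha$. The main point is the following.
\begin{itemize}
\item[$(*)$] Suppose that $p\in Q$, $x\in C_{\rho(p)}$ and $j<\w$. Then there is $q\in Q$ such that $h_\eta(q)=p$, $x\in C_q$, and the number played by player~I in $q$ immediately after $p$ is $j$.
\end{itemize}
Indeed, since $x\in U_{\rho(p)}$, player~I can move from $p$ by playing $j$ and a neighbourhood of $x$. After the reply we reach $c\in S^x$ with $\pi_0(c)=\rho(p)$. Lemma~\ref{lem:extension} gives $q\in S^x_\eta$ with $c\tle_0q$ and $\pi_\eta(q)=\rho(p)$. By definition, $h_\eta(q)=c^-=p$.

We show that the sets $C_p$, for splitting $p$, cover $A$. Let $(x,y)\in A^*$ and let $p_0$ be the empty position. As long as $p_n$ is early, we have $\rho(p_n)=p_n$, so $(*)$ with $j=y(n)$ gives $p_{n+1}$ with $h_\eta(p_{n+1})=p_n$ and $x\in C_{p_{n+1}}$. Suppose that this goes on forever. The union of the $p_n$ is then a play whose true stages are the $t(p_n)$, by Lemma~\ref{lem:branch}. In this play $m=\w$ and $x_0=x$, so player~I wins, which is impossible. Hence some $p_n$ is splitting, and $x\in C_{p_n}$.

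It remains to show that $C_p$ is independent when $p$ is splitting. Suppose that $((x_i)_{i<d},y)\in G^*$ and that $x_i\in C_p$ for all $i$. Let $m=n(t(p))$ and $p_m=p$. For $n\ge m$ we find $p_{n+1}$ such that
\[
h_\eta(p_{n+1})=p_n\qquad\text{and}\qquad x_{\iota(n+1)}\in C_{p_{n+1}}.
\]
The position $\rho(p_n)$ is either $p$, or $p_k$ for some $k>m$ with $\iota(k)=\iota(n+1)$. In both cases $x_{\iota(n+1)}\in C_{\rho(p_n)}$, so we can apply $(*)$ with $j=y(n-m)$. The union of the $p_n$ is a play whose true stages from the $m$th on are the $t(p_n)$, and the first marked one is $t(p)$. Its points are the given $x_i$, and its witness is $y$. So player~I wins it, a contradiction.
\end{proof}

\begin{corollary}\label{cor:dich}
The dichotomy holds for all analytic pairs. Under projective determinacy it holds for all projective pairs, and under the axiom of determinacy it holds for all pairs.
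\end{corollary}

\begin{proof}
The number $m$, the points $x_i$ and the witness are Borel functions of the play. For an analytic pair take $A^*$ and $G^*$ closed. The game is then Borel, and so determined \cite{Martin}. (Choice is not needed: a winning strategy in $L[r]$, where $r$ codes the game, remains winning by $\bP^1_1$ absoluteness.) In the other cases take $A^*=A\times\w^\w$ and $G^*=G\times\w^\w$.
\end{proof}

This gives Theorem~\ref{thm:main}, apart from its last sentence. Embed $X$ in a Polish space, and consider the pair $(X,G)$ in that space. The pair is colourable exactly when (1) holds. A homomorphism into it takes all its values in $X$, by Lemma~\ref{lem:vertices}.

At the first two levels no hypothesis on $G$ is needed, as was observed for graphs in \cite{LZ}.

\begin{proposition}\label{prop:low}
If $\alpha\le2$ and $X$ is Polish, then the dichotomy holds for $(X,G)$ for every hypergraph $G$ on $X$.
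\end{proposition}

\begin{proof}
Suppose that $(X,G)$ is not colourable. By Corollary~\ref{cor:dich}, it is enough to find a countable $G'\subseteq G$ with the same property. If $\alpha=1$, some point has an edge in each of its basic neighbourhoods, and we choose one edge for each. If $\alpha=2$, remove all basic open sets that are covered by countably many independent $\bS^0_2$ sets. What remains is a nonempty closed set $F$, and every nonempty relatively open subset of $F$ contains an edge. Choose one edge in each member of a countable base of $F$, and apply the Baire category theorem in $F$.
\end{proof}

\section{An injective embedding result}\label{sec:inj}

\begin{theorem}\label{thm:inj}
Let $\alpha\ge3$ and $d<\w$. If $(A,G)$ is an analytic pair that is not colourable, and $G$ is uniform, then there is an injective homomorphism into $(A,G)$.
\end{theorem}

This completes the proof of Theorem~\ref{thm:main}. For if $f$ is a homomorphism into an arbitrary pair, then the images of $\II$ and $\MM$ under $f$ form an analytic pair contained in it, which is not colourable by Theorem~\ref{thm:noncol}.

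We first explain the idea. Distinct vertices with the same run lie on a common edge, so they have distinct images under any homomorphism. To separate different runs, we reserve for each stage $t$ an open set $U_t$ that is avoided by all vertices whose run does not extend $t$. When $U_t$ is chosen, only finitely many commitments have been made. We will see that each of them can be destroyed by only boundedly many of any family of disjoint candidates for $U_t$.

\subsection*{Preparation}

After relativising, we assume that $X$ is recursively presented, $\alpha<\w_1^{\mathrm{ck}}$, and $A$ and $G$ are $\Sigma^1_1$. As in \cite{LZ}, we use the topologies introduced by Louveau \cite{Louveau}. Let $\tau_0$ be the topology of $X$. For $1\le\beta\le\eta$, let $\tau_\beta$ have as a base the $\Sigma^1_1$ sets that are $\bP^0_\gamma$ for some $1\le\gamma<1+\beta$. These topologies increase with $\beta$. Write $\cl_\beta$ for closure in $\tau_\beta$.

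We need Louveau's separation theorem \cite{Louveau}: for $1\le\gamma<\w_1^{\mathrm{ck}}$, if a $\Sigma^1_1$ set is separated from another $\Sigma^1_1$ set by a $\bP^0_\gamma$ set, then it is separated from it by a $\bP^0_\gamma$ set with a $\Delta^1_1$ code.

Let $X_0$ be the set of points of $X$ that are not $\Delta^1_1$. It is $\Sigma^1_1$ and co-countable, and its nonempty $\Sigma^1_1$ subsets are infinite. It is $\bP^0_2$, and so $\tau_\eta$-open. This is where we use $\alpha\ge3$.

\begin{lemma}\label{lem:louveau}\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $W\subseteq X$ is $\Sigma^1_1$ and $\beta<\eta$, then $\cl_\beta W$ is $\Sigma^1_1$ and $\tau_{\beta+1}$-open.
\item There is a nonempty $\Sigma^1_1$ set $Y\subseteq A\cap X_0$ such that every $\tau_\eta$-open set meeting $Y$ contains an edge of $G\cap X_0^d$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The set $\cl_\beta W$ is $\bP^0_{1+\beta}$, so it is enough to show that it is $\Sigma^1_1$. This is clear for $\beta=0$. For $\beta>0$, by Louveau's theorem, $x\notin\cl_\beta W$ if and only if there is a $\Delta^1_1$ code of a $\bP^0_{<1+\beta}$ set that contains $x$ and misses $W$. This condition is $\Pi^1_1$.

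(b) Let $Y$ consist of the points of $A\cap X_0$ that lie in no independent basic $\tau_\eta$-open set. It is nonempty, since singletons are independent and $(A,G)$ is not colourable. It has the stated property because $X_0$ is $\tau_\eta$-open.

Let $C$ be an independent $\Sigma^1_1$ set in $\bP^0_\gamma$. Applying Louveau's theorem to one coordinate at a time, we find $\bP^0_\gamma$ sets $C_i\supseteq C$ with $\Delta^1_1$ codes such that $\prod_{i<d}C_i$ misses $G$. Their intersection is independent. It follows, as in (a), that $Y$ is $\Sigma^1_1$.
\end{proof}

Let $Z=X^d\times\w^\w$, with a complete metric. For $e=((x_i)_{i<d},y)\in Z$, we call $e(i)=x_i$ the \emph{coordinates} of $e$. Fix effectively closed sets $\hat Y,\hat G\subseteq Z$ that project onto $\{(x,\dots,x):x\in Y\}$ and onto $G\cap X_0^d$, respectively.

For a stage $s$, let $I(s)=\{\iota(n(s))\}$ if $s$ is late, and $I(s)=\{0,\dots,d-1\}$ otherwise. Let $L(s)$ be the finite set $\{\beta<\eta:a_\beta<|s|\}$. Given $E_s\subseteq Z$, we write
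\[
V_s=\{e(i):e\in E_s,\ i\in I(s)\},\qquad W_s=\{e(\iota(n(s)+1)):e\in E_s\}.
\]
Informally, $V_s$ holds the candidates for the vertex through $s$, and $W_s$ those for the vertex requested at $s$. A \emph{ball} will mean a basic open ball of the recursive presentation.

\begin{definition}
Suppose that $U_{\rt}=X$ and that balls $U_s$ have been chosen for the nonempty $s\preceq t$. A \emph{configuration at $t$} is a family $(E_s)_{s\preceq t}$ of nonempty $\Sigma^1_1$ subsets of $Z$ such that:
\begin{enumerate}[label=(C\arabic*)]
\item $E_s\subseteq\hat Y$ if $s$ is early, and $E_s\subseteq\hat G$ otherwise;
\item $E_s\subseteq E_{h_\eta(s)}$ if $s$ is nonempty and not splitting;
\item $V_s\subseteq U_s$;
\item $V_s\subseteq\cl_\beta W_{h_{\beta+1}(s)}$ for all $\beta\in L(s)$.
\end{enumerate}
A \emph{refinement} is a configuration obtained by shrinking the sets $E_s$. A configuration \emph{avoids} $U\subseteq X$ if no coordinate of an element of any $E_s$ lies in $U$.
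\end{definition}

In any configuration,
\begin{equation}\label{eq:WV}
W_s\subseteq V_{\rho(s)}.
\end{equation}
For early $s$ this holds because $\rho(s)=s$. Otherwise $E_s\subseteq E_{\rho(s)}$ by (C2), and $\iota(n(s)+1)\in I(\rho(s))$ by the definition of $\rho$. Consequently, (C4) gives $V_r\subseteq\cl_\beta V_{\pi_{\beta+1}(r)}$ for $\beta\in L(r)$. Since $L(r)$ increases with $|r|$, iteration yields
\begin{equation}\label{eq:chain}
V_r\subseteq\cl_\beta W_{h_{\beta+1}(u)}\qquad\text{whenever }u\tle_{\beta+1}r\text{ and }\beta\in L(u).
\end{equation}

\begin{lemma}\label{lem:grow}
Let $t\ne\rt$, and let a configuration at $t^-$ be given. There is an infinite set $R\subseteq U_{\pi_0(t)}$ such that for any choice of a ball $U_t$ meeting $R$, the configuration extends to one at $t$ in which $E_t$ has diameter at most $2^{-|t|}$.
\end{lemma}

\begin{proof}
For $\gamma\le\eta$ let
\[
O_\gamma=U_{\pi_0(t)}\cap\bigcap\{\cl_\beta W_{h_{\beta+1}(t)}:\beta\in L(t),\ \beta<\gamma\}.
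\]
By Lemma~\ref{lem:louveau}(a), this set is $\Sigma^1_1$ and $\tau_\gamma$-open. We show by induction that it meets $W_{h_\gamma(t)}$. For $\gamma=0$ use \eqref{eq:WV} and (C3). At a limit $\gamma$, both $O_\gamma$ and $h_\gamma(t)$ agree with their values at all large $\beta<\gamma$.

For the successor step it suffices to show that $O_\beta$ meets $W_{h_{\beta+1}(t)}$, as any point of the intersection lies in $O_{\beta+1}$. This is the induction hypothesis if $h_{\beta+1}(t)=h_\beta(t)$. Otherwise take $u$ from Lemma~\ref{lem:two}(c). Then $\beta\in L(u)$, so by \eqref{eq:WV} and \eqref{eq:chain},
\[
W_{h_\beta(t)}\subseteq V_{\pi_\beta(t)}\subseteq\cl_\beta W_{h_{\beta+1}(t)}.
\]
The $\tau_\beta$-open set $O_\beta$ meets the first of these sets, so it meets $W_{h_{\beta+1}(t)}$.

Let $p=h_\eta(t)$ and $R=O_\eta\cap W_p$. This is a nonempty $\Sigma^1_1$ subset of $X_0$, so it is infinite. Let $U_t$ be a ball that meets $R$. If $t$ is not splitting, let
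\[
E=\{e\in E_p:e(\iota(n(t)))\in O_\eta\cap U_t\}.
\]
This is nonempty because $n(t)=n(p)+1$. If $t$ is splitting, then $p$ is early, so $R\subseteq Y$. In this case let $E$ be the set of $e\in\hat G$ whose coordinates all lie in $O_\eta\cap U_t$. It is nonempty by Lemma~\ref{lem:louveau}(b). In both cases, any nonempty $\Sigma^1_1$ subset of $E$ of small diameter can serve as $E_t$. (For early $t$, recall that all coordinates of an element of $\hat Y$ are equal.)
\end{proof}

The next lemma is where the finiteness of $d$ is essential.

\begin{lemma}\label{lem:avoid}
For every configuration there is $k<\w$ such that for any finite family $(B_j)$ of pairwise disjoint balls, for all but at most $k$ indices $j$, some refinement avoids $B_j$.
\end{lemma}

\begin{proof}
Let the configuration be $(E_s)_{s\preceq t}$. By recursion on $s$, let $E^j_s$ be the set of $e\in E_s$ such that:
\begin{itemize}
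\item no coordinate of $e$ lies in $B_j$;
\item $e\in E^j_{h_\eta(s)}$, if $s$ is nonempty and not splitting;
\item $e(i)\in\cl_\beta W^j_{h_{\beta+1}(s)}$ for all $i\in I(s)$ and $\beta\in L(s)$.
\end{itemize}
Here $W^j_r$ is defined from $E^j_r$. These sets are $\Sigma^1_1$, so if they are all nonempty they form the required refinement. Let $k_{\rt}=d$, and for $s\ne\rt$ let
\[
k_s=d+k_{h_\eta(s)}+d\sum_{\beta\in L(s)}k_{h_{\beta+1}(s)}.
\]
We claim that each $e\in E_s$ lies in $E_s^j$ for all but at most $k_s$ indices $j$.

Suppose that the claim holds for $r$. Then each $x\in\cl_\beta W_r$ lies in $\cl_\beta W^j_r$ for all but at most $k_r$ indices. For otherwise some $\tau_\beta$-neighbourhood of $x$ would miss $k_r+1$ of the sets $W^j_r$, and yet contain a point of $W_r$. Since the first requirement above excludes at most $d$ indices, the claim follows by induction. Now take $k=\sum_{s\preceq t}k_s$.
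\end{proof}

\subsection*{Construction}

Enumerate the stages in type $\w$, each after its proper initial segments. When we treat $t$, we choose $U_t$ and a configuration $(E^t_s)_{s\preceq t}$ at $t$. From then on $t$ carries a \emph{reserve}. This is initially $(E^t_s)_{s\preceq t}$, and it is refined at each later step. We begin with $U_{\rt}=X$ and $E^{\rt}_{\rt}=\hat Y$.

To treat $t\ne\rt$, apply Lemma~\ref{lem:grow} to the current reserve of $t^-$, and obtain $R$. Let $K$ be the sum of the numbers given by Lemma~\ref{lem:avoid} for the finitely many current reserves. Choose $K+1$ pairwise disjoint balls that meet $R$, have diameter at most $2^{-|t|}$, and have closures contained in $U_{\pi_0(t)}$. For one of these balls, every current reserve has a refinement that avoids it. Let $U_t$ be this ball.

Extend the current reserve of $t^-$ to $(E^t_s)_{s\preceq t}$, as in Lemma~\ref{lem:grow}. Then replace the reserve of every stage treated before $t$, including $t^-$, by a refinement that avoids $U_t$.

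\subsection*{Verification}

Let $f(v)$ be the unique point of $\bigcap_{t\in v}U_t$. This map is continuous. Note that $E^{t'}_s\subseteq E^t_s$ whenever $s\preceq t\preceq t'$.

Let $z$ have true stages $(t_n)$, and suppose first that $m=m(z)<\w$. By (C1) and (C2), the sets $E^{t_n}_{t_n}$ for $n\ge m$ form a decreasing sequence of nonempty subsets of $\hat G$. Their diameters tend to $0$, so they converge to some $e\in\hat G$. By (C3), applied to those $n$ with $\iota(n)=i$, we have $e(i)=f(v_i(z))$. So $f$ maps the edge $(v_i(z))_{i<d}$ into $G$. If $m(z)=\w$, the same argument with $\hat Y$ gives $f(v_0(z))\in Y\subseteq A$. Hence $f$ is a homomorphism into $(A,G)$.

Fix $t\ne\rt$. We claim that once $t$ has been treated, the reserve of every stage $t'$ that does not extend $t$ avoids $U_t$. For stages treated before $t$, we arranged this. If $t'$ is treated later, then by induction its configuration extends one that avoids $U_t$, and we only need to check the new set $E^{t'}_{t'}$. If $t'$ is not splitting, use (C2). If it is splitting, use (C4) with $\beta=0$, which belongs to $L(t')$ as $a_0=0$, and the fact that $X\setminus U_t$ is closed.

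Now let $v$ and $v'$ have different runs, and choose $t\in v$ that is not an initial segment of the run of $v'$. Then $f(v)\in U_t$. By the claim and (C3), for all long $t'\in v'$ the set $U_{t'}$ contains a point outside $U_t$. So $f(v')\notin U_t$. Finally, distinct vertices with the same run lie on a common edge, and $G$ is uniform. Thus $f$ is injective, and Theorem~\ref{thm:inj} is proved.

\subsection*{The remaining cases}

\begin{proposition}\label{prop:omega}
Let $\alpha\ge3$. Among the uniform analytic $\w$-dimensional hypergraphs on Polish spaces with no countable $\bS^0_\alpha$ colouring, none is least with respect to injective continuous homomorphisms.
\end{proposition}

\begin{proof}
Let $G$ be the Borel set of injective sequences in $2^\w$ whose range is somewhere dense. The $G$-independent sets are the nowhere dense sets, so $G$ has no countable colouring. Suppose that a hypergraph $K$ on a Polish space has a continuous homomorphism $g$ to $\MM^\w_\alpha$ and an injective continuous homomorphism $f$ to $G$. We show that $K$ has a countable $\bS^0_3$ colouring.

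Let $P_i$ be the set of $i$th coordinates of edges of $\MM^\w_\alpha$. The sets $B_i=f[g^{-1}[P_i]]$ are analytic and pairwise disjoint. Choose a dense $G_\delta$ set $D\subseteq2^\w$ in which each $B_i\cap D$ is relatively open. Suppose that the image $(x_i)$ of an edge of $K$ lies in $D$. Then $x_i\in B_i$ for all $i$, so each $x_i$ is isolated in the range of the sequence. This range is then nowhere dense, a contradiction. So $f^{-1}[D]$ is independent. The complement of $D$ is a countable union of closed nowhere dense sets, and their preimages are independent as well.
\end{proof}

\begin{remark}\label{rmk:two}
For $\alpha=2$, $d<\w$ and Polish spaces, there is a least uniform hypergraph for injective homomorphisms. It lives on $(d+1)^\w$, and has the edges $(s\conc(i+1)\conc0^\w)_{i<d}$ for $s\in(d+1)^{<\w}$. By the Baire category theorem it is not colourable. Given a non-colourable uniform $G$, the set $F$ from the proof of Proposition~\ref{prop:low} has no isolated points. Choose points $x_s\in F$ such that $x_{s\conc0}=x_s$, and $(x_{s\conc(i+1)})_{i<d}$ is an edge close to $x_s$ that does not contain it. Small disjoint neighbourhoods of these points form a Cantor scheme that gives the embedding.
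\end{remark}

\section{Graphs that are not analytic}\label{sec:beyond}

We now work in $\mathsf{ZFC}$. By the comment following Theorem~\ref{thm:inj}, injectivity follows from the dichotomy, so we need not mention it again.

\subsection{A lower bound}

\begin{proposition}\label{prop:thin}
Let $\alpha\ge3$, and let $C\subseteq2^\w$ be uncountable with no perfect subset. Let $G$ be the set of injective $d$-tuples from $C$. Then the dichotomy fails for $(2^\w,G)$.
\end{proposition}

\begin{proof}
Independent sets have finite intersection with $C$, so $G$ has no countable colouring. Suppose that $f$ is a homomorphism into $(2^\w,G)$. The set $f[\VV\setminus\II]$ is an analytic subset of $C$, hence countable. The preimages of its points and of its complement form a countable $\bS^0_3$ colouring of $\MM$. This contradicts Theorem~\ref{thm:noncol}.
\end{proof}

\subsection{Approximation by analytic sets}

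The next argument rests on an idea of Stern \cite{Stern}: a small inner model can describe only countably many Borel sets of a given rank, even with the help of forcing. A similar use of category to push a colouring down from a space of collapsing functions appears in \cite{Miller}.

Let $N$ be an inner model of $\mathsf{ZFC}$ in which the true $\w_1$ is inaccessible. For infinite $\kappa<\w_1$, let $\Omega_\kappa$ be the set of $g\in\kappa^\w$ that are generic over $N$ for the forcing $\kappa^{<\w}$. It is a dense $G_\delta$ set.

\begin{definition}
Let $E$ be a subset of a Polish space coded in $N$. It is \emph{analytic over $N$} if for all sufficiently large $\kappa<\w_1$ and all $g\in\Omega_\kappa$, it has an analytic code in $N[g]$. It is \emph{approximable over $N$} if each countable subset of $E$ is contained in a subset of $E$ that is analytic over $N$.
\end{definition}

\begin{proposition}\label{prop:approx}
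Suppose that $X$ and $\alpha$ are coded by reals in $N$. If $A$ and $G$ are approximable over $N$, then the dichotomy holds for $(A,G)$.
\end{proposition}

\begin{proof}
We will find a countable family $\mathcal B$ of $\bS^0_\alpha$ subsets of $X$ with the following property.
\begin{itemize}
\item[$(\dagger)$] If $(A',G')$ is colourable and both sets are analytic over $N$, then $A'$ is covered by the $G'$-independent members of $\mathcal B$.
\end{itemize}
This suffices. Suppose that there is no homomorphism into $(A,G)$, and that some $x\in A$ lies in no $G$-independent member of $\mathcal B$. Choose an edge of $G$ in each member of $\mathcal B$ containing $x$. Take $A'\subseteq A$ containing $x$, and $G'\subseteq G$ containing these edges, both analytic over $N$. By Corollary~\ref{cor:dich}, $(A',G')$ is colourable. This contradicts $(\dagger)$.

Let $(B_j)$ be the base of $X$ given by its code. If $\alpha=1$, let $\mathcal B$ be this base. Suppose that $\alpha\ge2$. An \emph{$N$-code of rank $1$} is a set $c\subseteq\w$ in $N$, and it denotes $\bigcup_{j\in c}B_j$. For $1<\gamma<\alpha$, an \emph{$N$-code of rank $\gamma$} is a set in $N$ of $N$-codes of smaller ranks, each tagged with its rank. It denotes the union of the complements of the sets denoted by its members. Since $\w_1$ is inaccessible in $N$, there are only countably many $N$-codes of each rank. So a code of rank $\gamma$ denotes a $\bS^0_\gamma$ set. Let $\mathcal B$ consist of the complements of the sets denoted by $N$-codes of rank $<\alpha$.

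To prove $(\dagger)$, take a sequence in $N$ of Borel codes for $\bP^0_{<\alpha}$ sets $F_n\subseteq2^\w\times X$ that is universal in the following sense: every countable family of $\bP^0_{<\alpha}$ subsets of $X$, together with $\emptyset$, is the family of sections $\{(F_n)_e:n<\w\}$ for some $e\in2^\w$. Call $e$ \emph{good} if these sections are $G'$-independent and cover $A'$. This is a $\Pi^1_1$ condition on $e$, relative to analytic codes for $A'$ and $G'$ and a real in $N$.

Fix a large $\kappa$. By Shoenfield absoluteness, $N[g]$ contains a good $e$ for every $g\in\Omega_\kappa$. There are only countably many nice names in $N$ for elements of $2^\w$. By the Baire category theorem and the Baire property, there are a name $\dot e$ and $p\in\kappa^{<\w}$ such that $\dot e^g$ is good for comeagre many $g\succ p$. For $q\succeq p$ let
\[
B_{n,q}=\{x:(\dot e^g,x)\in F_n\text{ for comeagre many }g\succ q\}.
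\]
These sets cover $A'$, again by the Baire property. They are $G'$-independent, because an edge has only countably many vertices, and so for some $g$ with $\dot e^g$ good they would all lie in the section of $F_n$ at $\dot e^g$.

It remains to see that $B_{n,q}\in\mathcal B$. For Borel $C\subseteq2^\w\times X$ let
\[
C^q=\{x:(\dot e^g,x)\in C\text{ for non-meagre many }g\succ q\}.
\]
If $C=\bigcup_k[s_k]\times B_{j_k}$ is open, then $C^q$ is the union of those $B_{j_k}$ for which some $r\succeq q$ forces $s_k\prec\dot e$. If $C$ is the union of the complements of sets $C_k$, then
\[
C^q=\bigcup_k\bigcup_{r\succeq q}\big(X\setminus C_k^r\big).
\]
These equations define a recursion within $N$, which turns a $\bS^0_\gamma$ code for $C$ into $N$-codes of rank $\gamma$ for the sets $C^q$. When $C$ is the complement of $F_n$, the set $B_{n,q}$ is the complement of $C^q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:strength}]
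(a) Clearly (ii) implies (i). If $\w_1^{L[r]}=\w_1$, then there is an uncountable coanalytic set with no perfect subset (see \cite{Kanamori}). The hypergraph of Proposition~\ref{prop:thin} is then coanalytic. So (i) implies (iii).

Assume (iii). Let $G$ be $\Sigma^1_2(r)$, where $r$ also codes $X$ and $\alpha$, and let $N=L[r]$. By (iii), $\w_1$ is inaccessible in $N$. Write $G=\{x:(\exists y)\ \phi(x,y)\in\mathrm{WO}\}$, with $\phi$ a Borel function coded in $N$. For $\zeta<\w_1$, the set of $x$ for which some $\phi(x,y)$ is a well-ordering of type less than $\zeta$ is analytic over $N$. These sets increase with $\zeta$ and have union $G$. So $G$ is approximable over $N$, and Proposition~\ref{prop:approx} gives (ii).

(b) Let $s$ be a countable sequence of ordinals from which $X$ and $G$ are definable. We may assume that $s$ also codes $\alpha$ and the ambient Polish space. Let $N$ be the extension of the ground model by $s$. We use the following facts from \cite{Solovay}.
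\begin{itemize}
\item $\w_1$ is inaccessible in $N$.
\item Every real lies in $N[h]$ for some $\mu<\w_1$ and $h\in\Omega_\mu$.
\item If $E\subseteq\w^\w$ is definable from $s$, then there is a formula $\psi$ with parameters in $N$ such that for all such $h$ and all $x\in\w^\w\cap N[h]$, we have $x\in E$ if and only if $N[h]\models\psi(x)$.
\end{itemize}
By the second fact, every countable subset of $E$ is contained in one of the sets $E^\mu=E\cap\bigcup_{h\in\Omega_\mu}N[h]$. By the third, $x\in E^\mu$ if and only if there are $h\in\Omega_\mu$ and a nice name $\dot x\in N$ such that $x=\dot x^h$ and some $p\prec h$ forces $\psi(\dot x)$. This is an analytic definition from any enumeration of the subsets of $\mu$ in $N$. So $E^\mu$ is analytic over $N$, and $E$ is approximable over $N$. The same holds in other Polish spaces, by pulling back along a continuous surjection from $\w^\w$ coded in $N$. Now apply Proposition~\ref{prop:approx} to the pair $(X,G)$.

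For the equiconsistency, consider $L(\mathbb R)$ in the model of (b). It satisfies $\mathsf{ZF+DC}$, and each of its elements is definable from ordinals and a real. Every separable metrisable space embeds in the Hilbert cube, and both alternatives are witnessed by reals. So the conclusion holds in $L(\mathbb R)$ for all $X$ and $G$. Conversely, the proof that (i) implies (iii) uses only $\mathsf{ZF+DC}$, and in that theory (iii) implies that $\w_1$ is inaccessible in $L$.
\end{proof}

\section{Questions}\label{sec:questions}

We do not claim that the injection of Theorem~\ref{thm:inj} has a continuous inverse.

\begin{question}
Let $\alpha\ge3$. Is there a finite family of analytic graphs with no countable $\bS^0_\alpha$ colouring, such that every analytic graph with no such colouring receives a homomorphism from one of them that is a topological embedding?
\end{question}

For coanalytic graphs, Theorem~\ref{thm:strength} shows that the dichotomies at the levels $\alpha\ge3$ are all equivalent.

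\begin{question}
Over $\mathsf{ZF+DC}$, does the dichotomy for all graphs at level $3$ imply the dichotomy for all graphs at every level?
\end{question}

Finally, the graphs $H_\alpha$ of \cite{GLTZ} have no countable $\bS^0_\alpha$ colouring, so Theorem~\ref{thm:main} gives an injective continuous homomorphism from $\MM^2_\alpha$ to $H_\alpha$.

\begin{question}
For a double successor $\alpha\ge4$, is there a continuous homomorphism from $H_\alpha$ to $\MM^2_\alpha$?
\end{question}

\begin{thebibliography}{DGHT24}

\bibitem[CMS20]{CMS}
R.~Carroy, B.~D. Miller and D.~T. Soukup, \emph{The open dihypergraph dichotomy and the second level of the Borel hierarchy}, Contemp. Math. 752 (2020); arXiv:1803.03205.

\bibitem[DGHT24]{DGHT}
A.~Day, N.~Greenberg, M.~Harrison-Trainor and D.~Turetsky, \emph{Iterated priority arguments in descriptive set theory}, Bull. Symb. Log. 30 (2024); arXiv:2211.07958.

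\bibitem[DSR07]{DSR}
G.~Debs and J.~Saint Raymond, \emph{Borel liftings of Borel sets: some decidable and undecidable statements}, Mem. Amer. Math. Soc. 187 (2007), no.~876.

\bibitem[GLTZ26]{GLTZ}
N.~Greenberg, D.~Lecomte, D.~Turetsky and M.~Zelen\'y, \emph{Topology, forcing, and graph colourings}, arXiv:2604.05554 (2026).

\bibitem[Kan03]{Kanamori}
A.~Kanamori, \emph{The higher infinite}, 2nd ed., Springer, 2003.

\bibitem[Kan97]{Kanovei}
V.~Kanovei, \emph{Two dichotomy theorems on colourability of non-analytic graphs}, Fund. Math. 154 (1997), 183--201.

\bibitem[KST99]{KST}
A.~S. Kechris, S.~Solecki and S.~Todor\v{c}evi\'c, \emph{Borel chromatic numbers}, Adv. Math. 141 (1999), 1--44.

\bibitem[Lec07]{Lec07}
D.~Lecomte, \emph{On minimal non-potentially closed subsets of the plane}, Topology Appl. 154 (2007), 241--262.

\bibitem[Lec09]{Lec09}
D.~Lecomte, \emph{A dichotomy characterizing analytic digraphs of uncountable Borel chromatic number in any dimension}, Trans. Amer. Math. Soc. 361 (2009), 4181--4193.

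\bibitem[LZ14]{LZ}
D.~Lecomte and M.~Zelen\'y, \emph{Baire-class $\xi$ colorings: the first three levels}, Trans. Amer. Math. Soc. 366 (2014), 2345--2373.

\bibitem[LZ18]{LZinj}
D.~Lecomte and M.~Zelen\'y, \emph{Analytic digraphs of uncountable Borel chromatic number under injective definable homomorphism}, arXiv:1811.04738 (2018).

\bibitem[Lou80]{Louveau}
A.~Louveau, \emph{A separation theorem for $\Sigma^1_1$ sets}, Trans. Amer. Math. Soc. 260 (1980), 363--378.

\bibitem[LSR87]{LSR}
A.~Louveau and J.~Saint Raymond, \emph{Borel classes and closed games: Wadge-type and Hurewicz-type results}, Trans. Amer. Math. Soc. 304 (1987), 431--467.

\bibitem[Mar75]{Martin}
D.~A. Martin, \emph{Borel determinacy}, Ann. of Math. 102 (1975), 363--371.

\bibitem[Mil26]{Miller}
B.~Miller, \emph{Two generalizations of the $\mathbb G_0$ dichotomy}, arXiv:2610.25587 (2026).

\bibitem[Mon14]{Montalban}
A.~Montalb\'an, \emph{Priority arguments via true stages}, J. Symb. Log. 79 (2014), 1315--1335.

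\bibitem[Sol70]{Solovay}
R.~M. Solovay, \emph{A model of set-theory in which every set of reals is Lebesgue measurable}, Ann. of Math. 92 (1970), 1--56.

\bibitem[Ste84]{Stern}
J.~Stern, \emph{On Lusin's restricted continuum problem}, Ann. of Math. 120 (1984), 7--37.

\end{thebibliography}

\end{document}
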